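\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C^\infty}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sR}{\mathsf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\us}{\underline\sigma}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Gaussian scaling limits for random walks\\ on long range percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider supercritical long range percolation on $\Z^d$, $d\ge2$, with connection probabilities asymptotic to $\beta|x-y|^{-s}$. The simple random walk on the infinite cluster is known to have a stable scaling limit when $d<s<d+2$. We prove a quenched invariance principle for every $s\ge d+2$. For $s>d+2$ the scaling is diffusive. For $s=d+2$ and $d\ge3$ it is $\sqrt{n\log n}$, with an explicit constant. For $s=4$ and $d=2$ it is $\sqrt{n(\log n)^{a+o(1)}}$, where $a=\pi^2\beta\theta^2/(2+\pi^2\beta\theta^2)$ and $\theta$ is the density of the infinite cluster. Nearest neighbour edges need not be open.
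\end{abstract}

\section{Introduction}

\subsection{Background}
In long range percolation, introduced by Schulman \cite{Sch}, any two vertices of $\Z^d$ are joined independently, with a probability that decays like the power $-s$ of their distance. Work on the random walk on the infinite cluster has dealt with recurrence and transience \cite{Be,Ba}, with heat kernels \cite{CS1,CCK}, and with scaling limits.

For $d\ge2$ and $d<s<d+2$ the scaling limit is a stable process. This was conjectured in \cite{BB}, and proved by Crawford and Sly \cite{CS2} for $s<d+1$ and by Berger and Tokushige \cite{BT} for $s\ge d+1$.

For $s>d+2$ an annealed invariance principle follows from \cite{KV,DFGW}. Biskup, Chen, Kumagai and Wang \cite{BCKW} proved the quenched one for $s>2d$, when all nearest neighbour edges are open. They also showed that the corrector is not sublinear everywhere if $d+2<s<2d$. In \cite[Section 2.4]{BCKW} they list as open problems the range $d+2<s\le2d$ (announced earlier in \cite{BK}) and the removal of the nearest neighbour assumption.

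At $s=d+2$ the second moment of a step diverges logarithmically, and we know of no earlier scaling limit, quenched or annealed. The closest results are those of Bou-Rabee and Dario \cite{BD} and of Chen, Gu and Wang \cite{CGW}. They concern a different model, in which every edge is present and has a random conductance comparable to $|x-y|^{-d-2}$.

\subsection{Notation and definitions}
Let $d\ge2$. We write $|x|$ for the Euclidean norm, $\mathsf v_d$ for the volume of the unit ball, $\Lambda_r(x)=(x+[-r,r]^d)\cap\Z^d$ and $\Lambda_r=\Lambda_r(0)$. Let $P:\Z^d\setminus\{0\}\to[0,1]$ be invariant under permutations and sign changes of the coordinates, with
\begin{equation}\label{eq:P}
P(z)\sim\beta|z|^{-s}\quad\text{as }|z|\to\infty,\qquad\beta>0 .
\end{equation}
Under the measure $\mu$, with expectation $\E$, the edges $\{x,y\}$ are open ($\omega_{xy}=1$) independently with probabilities $P(y-x)$. The graph of open edges of length at most $\ell$ is denoted by $\omega^{\le\ell}$.

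We call the model \emph{supercritical} if $P(z)=1$ for some $z$, or if for some $\gamma<1$ the model with probabilities $1-(1-P)^\gamma$ percolates. There is then a unique infinite cluster $\cC$ \cite{AKN}. Set $\theta=\mu(0\in\cC)$ and $\mu_0=\mu(\,\cdot\mid0\in\cC)$, and let $\E_0$ be the expectation under $\mu_0$.

Let $\sR$ be the effective resistance from $0$ to infinity in $\omega$, which is infinite if $0\notin\cC$, and let $\sR'$ be an independent copy. Two constants appear in the result:
\[
\kappa=\E\Big[\frac1{1+\sR+\sR'}\Big]\quad(d\ge3),\qquad a=\frac{\pi^2\beta\theta^2}{2+\pi^2\beta\theta^2}\quad(d=2).
\]
For $d\ge3$ we put $a=1$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{The random walk and the mode of convergence}
Let $(X_n)$ be the simple random walk on $\omega$ started at $0$, and let $P^\omega$ be its quenched law. The annealed law is $\int P^\omega\,d\mu_0$. In the stable regime, repeated crossings of a single long edge prevent convergence in the Skorohod topology, and $L^q[0,1]$ is used instead. For $s\ge d+2$ this obstruction disappears. We prove convergence in the Skorohod space $D([0,\infty),\mathbb R^d)$ to a continuous limit, which implies convergence in every $L^q[0,1]$.

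\subsection{Statement of the main result}
We first recall what is known in the stable regime.

\begin{theorem}[\cite{CS2,BT}]\label{thm:old}
Let $d\ge2$, $s\in(d,d+2)$ and $q\in[1,\infty)$. For $\mu_0$-a.e.\ $\omega$, the law of $(n^{-1/(s-d)}X_{\lfloor nt\rfloor})_{t\in[0,1]}$ converges weakly on $L^q[0,1]$ to that of an isotropic $(s-d)$-stable process.
\end{theorem}

Our result covers all the remaining exponents.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $s\ge d+2$, and suppose that the model is supercritical. There is a deterministic sequence $(D_n)$ such that, for $\mu_0$-a.e.\ $\omega$, the law of $(X_{\lfloor nt\rfloor}/\sqrt{nD_n})_{t\ge0}$ under $P^\omega$ converges weakly to that of standard Brownian motion. Moreover:
\begin{enumerate}
\item[(i)] if $s>d+2$, then $D_n$ is a positive constant;
\item[(ii)] if $s=d+2$ and $d\ge3$, then $\kappa>0$ and $\displaystyle D_n=\frac{\beta\,\mathsf v_d\,\kappa}{2\,\E[\deg(0);0\in\cC]}\,\log n$;
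\item[(iii)] if $s=4$ and $d=2$, then $D_n=(\log n)^{a+o(1)}$.
\end{enumerate}
\end{theorem}

Annealed convergence follows by integration. Part (i) answers the two problems of \cite{BCKW} mentioned above, for supercritical models of the form \eqref{eq:P}.

In the model of \cite{BD,CGW} the limit depends only on the mean conductance. Here a long edge acts in series with the resistances at its two ends, which produces $\kappa$. In the plane these resistances grow with the scale. Heuristically, the conductivity $\sigma$ and the two-point resistance $\rho$ at distance $e^t$ obey
\[
\sigma'(t)=\frac{\pi\beta\theta^2}{2\rho(t)},\qquad\rho'(t)=\frac1{\pi\sigma(t)},
\]
whose solutions satisfy $\sigma(t)\asymp t^a$. Sections \ref{sec:upper} and \ref{sec:flows} prove the two inequalities behind this system.

The theorem has some limitations. In (iii) we identify only the exponent of $D_n$. We assume all lattice symmetries, whereas \cite{BT} assumes only $P(z)=P(-z)$. We also exclude a model that percolates exactly at its critical point, which for $s<2d$ cannot happen \cite{Be}.

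\subsection{Outline of the proof and structure of the paper}
As in \cite{CS2,BT}, we separate the steps of the walk by length. We do not use a coupling. Instead we show that the quenched characteristic function at an exponential time is nearly deterministic. Its mean solves a variational problem, which we estimate by adding the edges in order of length.

Section \ref{sec:twist} sets this up and gives a criterion for convergence. Section \ref{sec:est} contains connectivity estimates and a variance bound. Section \ref{sec:upper} bounds the variational problem from above. Section \ref{sec:short} treats the short steps, and Section \ref{sec:proof} proves Theorem \ref{thm:main}. The matching lower bound, Proposition \ref{prop:flow}, is proved in Section \ref{sec:flows}.

Several ideas are borrowed. Twisted resolvents are the Bloch waves of periodic homogenization \cite{CV}. Bounding their variance by resampling edges follows Naddaf and Spencer \cite{NS} and Gloria and Otto \cite{GO}. The use of stationarity to bound gradients of the Green function comes from \cite{DD}. The lower bound is a rigorous form of the effective medium approximation \cite{Ki}. We also use Stampacchia's truncation and Widman's hole filling.

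\section{Twisted resolvents}\label{sec:twist}
Let $(Z_t)$ be the continuous time walk that crosses each adjacent open edge at rate one. It does not explode, because $\E\deg(0)<\infty$, and $X$ is its jump chain. The environment seen from $Z$ is reversible and ergodic under $\mu_0$.

\subsection{The variational problem}
A \emph{twist} is a function $\zeta:\Z^d\to\mathbb C$ with $\zeta(-z)=\overline{\zeta(z)}$ and $|\zeta(z)|\in\{0,1\}$. For an edge $e=\{x,y\}$, define a Hermitian matrix $B_e$ by
\[
\langle g,B_eg\rangle=b_e(g):=|g(x)|^2+|g(y)|^2-2\operatorname{Re}\big(\overline{g(x)}\,\zeta(y-x)\,g(y)\big).
\]
Put $H=\sum_e\omega_eB_e$ and $G=(\lambda+H)^{-1}$ for $\lambda>0$, and write $G^\circ$ for $G$ when $\zeta\equiv1$. Let $W_t$ be the product of $\zeta(Z_{t'}-Z_{t'-})$ over the jump times $t'\le t$. Then $G(x,y)=\int_0^\infty e^{-\lambda t}E^\omega_x[W_t;Z_t=y]\,dt$, so $|G|\le G^\circ$. Define
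\[
\psi_\lambda(x)=\lambda\sum_yG(x,y)=\int_0^\infty\lambda e^{-\lambda t}E_x^\omega[W_t]\,dt .
\]
This is the unique bounded solution of $(\lambda+H)\psi=\lambda$, and $|\psi_\lambda|\le1$.

A \emph{field} is a bounded, translation covariant random function on $\Z^d$. For a field $g$ let $\cE(g)=\frac12\E\sum_z\omega_{0z}b_{0z}(g)$. Let $\cE_0(g)$ be the same expression with $\E_0$, and let $\|g\|_0^2=\E_0|g(0)|^2$. The field $\psi_\lambda$ attains the minimum
\begin{equation}\label{eq:J}
J_\lambda:=\min_g\big\{\cE(g)+\lambda\E|g(0)-1|^2\big\}=\lambda\,\E[1-\psi_\lambda(0)]\le\min\{\cE(1),\lambda\}.
\end{equation}
In particular $J_\lambda$ increases with $\lambda$ and with $P$.

Define $m_\lambda\in(0,1]$, $\Sigma_\lambda\ge0$ and $f_\lambda$ by
\[
m_\lambda=\E_0\psi_\lambda(0)=\frac\lambda{\lambda+\Sigma_\lambda},\qquad f_\lambda=\psi_\lambda/m_\lambda .
\]
Then $Hf_\lambda=\Sigma_\lambda-\lambda(f_\lambda-1)$, and $f_\lambda$ attains the minimum
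\[
\Sigma_\lambda=\min\big\{\cE_0(g)+\lambda\|g-1\|_0^2:\ \E_0g(0)=1\big\}\le\cE(1)/\theta .
\]
It follows that, for $\lambda\le\lambda'$,
\begin{equation}\label{eq:var}
\frac{d\Sigma_\lambda}{d\lambda}=\|f_\lambda-1\|_0^2,\qquad
\cE_0(f_\lambda-f_{\lambda'})+\lambda\|f_\lambda-f_{\lambda'}\|_0^2\le\Sigma_{\lambda'}-\Sigma_\lambda,\qquad
\theta m_\lambda\Sigma_\lambda\le J_\lambda .
\end{equation}

\subsection{Changing one edge}
Fix $e=\{0,z\}$. The superscripts $+$ and $-$ mean that $e$ is set to be open or closed. The resolvent identity reads
\begin{equation}\label{eq:res}
\psi^+-\psi^-=-G^-B_e\psi^+ .
\end{equation}
If $|\zeta(z)|=1$, then $B_e=\delta_e\delta_e^*$ with $\delta_e=\one_0-\overline{\zeta(z)}\one_z$. Writing $\varrho_e=\langle\delta_e,G^-\delta_e\rangle$, we then have
\begin{equation}\label{eq:rank}
\langle\delta_e,\psi^-\rangle=(1+\varrho_e)\langle\delta_e,\psi^+\rangle,\qquad G^-\delta_e=(1+\varrho_e)G^+\delta_e .
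\end{equation}
The law of $\omega^-$ has density at most $1/(1-P(z))$ with respect to $\mu$. This is bounded uniformly over those $z$ with $P(z)<1$, a fact we use without further comment. Finally, set
\[
\cK_z(h)=\min_{g\in\ell^2}\big\{\langle g,(\lambda+H^-)g\rangle+b_e(h+g)\big\}.
\]

\begin{lemma}\label{lem:edge}
(a) If $|\zeta(z)|=1$, then $|\psi^+(0)-\psi^-(0)|\le\big(1+G^{\circ,-}(0,z)\big)\,b_e(\psi^-)^{1/2}$.

(b) Regard $J_\lambda$ as a function of the parameter $p=P(z)=P(-z)$. Then $0\le\partial_pJ_\lambda\le4$. If $p\le\frac12$, then for every $\eps>0$,
\[
\partial_pJ_\lambda\le(1+\eps)\,\E\cK_z(1)+C_\eps J_\lambda/\lambda .
\]
\end{lemma}

\begin{proof}
(a) By the strong Markov property, $|G^-(0,z)|\le\min\{G^-(0,0),G^-(z,z)\}$. So $\varrho_e$ is the sum of the two nonnegative numbers $G^-(x,x)-\operatorname{Re}(\overline{\zeta(z)}G^-(0,z))$, $x\in\{0,z\}$. Hence $|G^-\delta_e(0)|\le\varrho_e+|G^-(0,z)|$. Now apply \eqref{eq:res} and \eqref{eq:rank}.

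(b) We use Russo's formula, \eqref{eq:res} and translation invariance. The sums converge absolutely because $\sum_x|G(x,y)|\le1/\lambda$. We obtain
\[
\partial_pJ_\lambda=\lambda\,\E\sum_x(G^-B_e\psi^+)(x)=\E\langle\psi^-,B_e\psi^+\rangle=\E\cK_z(\psi^-).
\]
The last equality holds because the minimizer in $\cK_z(\psi^-)$ is $\psi^+-\psi^-$. Now $\cK_z$ is a nonnegative quadratic form bounded by $b_e$. Write $\psi^-=1+(\psi^--1)$ and use $\E|\psi(0)-1|^2\le J_\lambda/\lambda$.
\end{proof}

For $M>0$ let $\mathsf T_M$ be the projection of $\mathbb C$ onto the closed disc of radius $M$ about $0$, and set
\[
h_{\lambda,M}=(\psi_\lambda-1)-\mathsf T_M(\psi_\lambda-1).
\]

\begin{lemma}\label{lem:trunc}
If $|\zeta|\equiv1$, then
\[
\theta\,\cE_0(h_{\lambda,M})\le\sum_zP(z)\,|1-\zeta(z)|^2\,\mu\big(|\psi_\lambda^+(0)-1|>M,\ 0\in\mathcal C^{\infty,+}\big),
\]
where $+$ refers to the edge $\{0,z\}$.
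\end{lemma}

\begin{proof}
Write $\psi=1+\chi+h$ with $\chi=\mathsf T_M(\psi-1)$, and pair the equation $H\psi+\lambda(\psi-1)=0$ with $h$ under $\E_0$. We have $\operatorname{Re}(\bar h(\psi-1))\ge0$. We also have $\operatorname{Re}\langle\chi,B_eh\rangle\ge0$, because $\mathsf T_M$ is a projection onto a convex set and commutes with rotations. Therefore $\cE_0(h)\le|\cE_0(1,h)|$. Apply the Cauchy--Schwarz inequality over the edges that have an endpoint where $h\ne0$.
\end{proof}

\subsection{A criterion for quenched convergence}
From now on $n$ runs through the powers of two, unless stated otherwise. Given $R_n>0$ and a set of lengths $\mathcal I_n$, let $U^n_t$ be $R_n^{-1}$ times the sum of those jumps of $Z$ up to time $nt$ whose length is in $\mathcal I_n$. For $\xi\ne0$ consider the twist that equals $e^{i\xi\cdot z/R_n}$ if $|z|\in\mathcal I_n$, and $1$ otherwise. For this twist $W_{nt}=e^{i\xi\cdot U_t^n}$.

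\begin{lemma}\label{lem:crit}
Let $\sigma\ge0$. Suppose that, for every $\xi\neq0$, we have $n\Sigma_{1/n}\to\sigma^2|\xi|^2/2$, and that for every $\delta>0$ there are $\lambda'=\lambda'_n\ge1/n$ and $M=M_n\le\delta$ with
\begin{equation}\label{eq:crit}
\sum_n\Big[n(\Sigma_{\lambda'}-\Sigma_{1/n})+n\,\cE_0(h_{\lambda',M})+\|\psi_{\lambda'}-1\|_0^2\Big]<\infty .
\end{equation}
Then, for $\mu_0$-a.e.\ $\omega$, $U^n$ converges weakly under $P^\omega$ to $\sigma$ times a standard Brownian motion.
\end{lemma}

\begin{proof}
We use a maximal inequality in the spirit of \cite{KV}: for every field $g$ and every twist,
\begin{equation}\label{eq:max}
\E_0P^\omega\Big(\sup_{t\le T}|g(Z_t)|>\delta\Big)\le e\,\delta^{-2}\big(\|g\|_0^2+T\cE_0(g)\big).
\end{equation}
To see this, let $\tau$ be the hitting time of $\{|g|>\delta\}$ and put $v(x)=E_x^\omega e^{-\tau/T}$. Among fields that are at least $1$ on this set, $v$ minimizes the untwisted form $\|\cdot\|_0^2+T\cE_0(\cdot)$, and the minimum is $\E_0v(0)$. Compare with $|g|/\delta$, noting that $||g(x)|-|g(y)||^2\le b_{xy}(g)$.

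Let $f=f_{1/n}$. Since $m_{\lambda'}\to1$, for large $n$ we have $|f-1|\le|f-f_{\lambda'}|+2|h_{\lambda',M}|+3\delta$. By \eqref{eq:var}, \eqref{eq:crit} and \eqref{eq:max}, for a.e.\ $\omega$ and every $T$,
\[
\sup_{t\le Tn}|f(Z_t)-1|\to0\quad\text{in $P^\omega$-probability}.
\]
By Fubini's theorem, for a.e.\ $\omega$ this holds for Lebesgue-a.e.\ $\xi$. Fix such an $\omega$.

The process $W_tf(Z_t)+\int_0^tW_{t'}Hf(Z_{t'})\,dt'$ is a martingale. Here $nHf=n\Sigma_{1/n}-(f-1)$, and $|f|\le1/m_{1/n}\le C$. Hence
\[
e^{i\xi\cdot U_t^n}+\tfrac12\sigma^2|\xi|^2\int_0^te^{i\xi\cdot U^n_{t'}}dt'
\]
differs from a martingale by a process whose supremum over $[0,T]$ tends to $0$ in $L^1(P^\omega)$. It follows that $E^\omega[e^{i\xi\cdot(U_t^n-U^n_{t'})}\mid\mathcal F_{nt'}]\to e^{-\sigma^2|\xi|^2(t-t')/2}$ in $L^1$, where $(\mathcal F_t)$ is the filtration of $Z$. It also follows that $E^\omega e^{i\xi\cdot(U^n_{\tau_n+\eps_n}-U^n_{\tau_n})}\to1$ for uniformly bounded stopping times $\tau_n$ and $\eps_n\downarrow0$. Convergence of characteristic functions almost everywhere implies weak convergence. So the first statement gives the finite dimensional distributions, and the second gives tightness by Aldous' criterion \cite{Al}.
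\end{proof}

\section{Some quantitative connectivity estimates}\label{sec:est}
Put $u=\log n$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-p})$ for every $p$. We freely intersect polynomially many translates of such events. For $S\subset\Z^d$ let $\cD(g;S)=\sum_{\{x,y\}\subset S}\omega_{xy}|g(x)-g(y)|^2$, and let $\cD(g)=\cD(g;\Z^d)$.

The proofs in this section use the presence of edges of length at most $n^{1/4}$ only. They therefore also apply, with the same constants, to $\omega^{\le L_0}$ for any $L_0\ge n^{1/4}$.

\subsection{The backbone}
Call a stationary family \emph{quasi-local} if, for every $r$, its value at $0$ agrees with a function of the edges inside $\Lambda_r$ outside an event of probability $Ce^{-r^c}$.

\begin{lemma}\label{lem:back}
There are $K<\infty$ and a set $\cB\subset\cC$, which is a translation covariant function of $\omega^{\le K}$, such that $\mu(0\in\cB)>0$ and $\one_\cB$ is quasi-local. With probability at least $1-Ce^{-r^c}$, any two points of $\cB\cap\Lambda_r$ are connected in $\omega^{\le K}$ inside $\Lambda_{3r}$.
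\end{lemma}

\begin{proof}
If $P(z)=1$ for some $z$, then the cosets of a subgroup of finite index are connected by deterministic edges. Any two cosets are joined inside $\Lambda_r$ with probability at least $1-Ce^{-cr}$, so $\cB=\Z^d$ will do.

Otherwise we use B\"aumler's theorem \cite[Theorem 1.8 and Remark 1.5]{Ba}. It states that for every $\eps>0$, with probability tending to one as $N\to\infty$, the open edges inside a cube of side $N$ form a component with at least $(\theta-\eps)N^d$ vertices. Take $\eps=100^{-d}\theta$, and choose $t$ so that the cluster of $0$ has at least $t$ vertices with probability at most $\theta+\eps$. Call vertices with this property large.

Tile $\Z^d$ by blocks of odd side $N$. Call a block $Q$ good if each block in the concentric cube $3Q$ contains a component with at least $(\theta-\eps)N^d$ vertices, and all such components are connected inside $3Q$. By B\"aumler's theorem and the ergodic theorem, with probability tending to one the largest component of $3Q$ misses at most $3\eps|3Q|$ of its large vertices. Hence $Q$ is good with probability tending to one.

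Fix a large $N$ and put $K=3dN$. By \cite{LSS} the good blocks dominate a site percolation of density close to one. By \cite[Theorem 1.1]{DP}, with probability at least $1-Ce^{-cr}$, a connected set of good blocks covers a fraction $1-\eps$ of a given cube $\Lambda$ of side $r$. Then $\omega^{\le K}$ restricted to $\Lambda$ has a component with at least $(\theta-2\eps)|\Lambda|$ vertices. Call such a component a giant. With probability at least $1-Ce^{-cr}$, at most $(\theta+2\eps)|\Lambda|$ vertices of $\Lambda$ are large in $\omega^{\le K}$, by finite range dependence. On these two events, the giant of $\Lambda$ contains every giant of every subcube of side at least $r/5$.

Let $\cB$ be the set of $x$ that lie in a giant of $\Lambda_{2^j}(x)$ for all $j\ge j_0$. The nesting property gives quasi-locality and the connection statement. Averaging over $x\in\Lambda_{2^{j_0-1}}$, it also gives $\mu(0\in\cB)\ge\theta/4$ when $j_0$ is large.
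\end{proof}

By quasi-locality, $\cB$ meets $\Lambda_r$ with probability at least $1-Ce^{-r^c}$. Let $x^*$ be the point of $\cB$ nearest to $x$. For lattice neighbours $x,y$, let $\mathfrak p_{xy}$ be a self-avoiding path in $\omega^{\le K}$ from $x^*$ to $y^*$ that lies in the smallest possible cube about $x$. Ties are broken covariantly. These objects are quasi-local, and the size of the cube has a stretched exponential tail. In particular, w.o.p.\ for every cube $Q\subset\Lambda_{n^p}$ and every $g$,
\begin{equation}\label{eq:crude}
\sum_{x,y\in Q,\ |x-y|=1}|g(x^*)-g(y^*)|^2\le u^C\,\cD(g;Q'),
\end{equation}
where $Q'$ is the $u^C$-neighbourhood of $Q$. The next lemma is close to estimates in \cite{Ba}.

\begin{lemma}\label{lem:explore}
Explore the cluster of $0$ breadth first, stopping when it is exhausted or when $\cB$ is reached. W.o.p.\ this takes at most $u^C$ steps. Among the edges revealed in the first $u^C$ steps, one is longer than $\ell$ with probability at most $u^{C'}\ell^{-2}$. For $L\ge u$, the sum of $|e|^2$ over those of length at most $L$ has second moment at most $u^{C'}L^2$.
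\end{lemma}

\begin{proof}
Condition on $\omega^{\le K}$. The longer edges revealed at each step are dominated by an independent copy of the edges at one vertex. This gives the last two claims, and shows that $u^C$ steps stay in $\Lambda_{n^p}$ with probability $1-O(n^{-p})$. W.o.p.\ each $y\in\Lambda_{n^p}$ has a point of $\cB$ at distance between $u$ and $u^{C_0}$. When $y$ is explored, the edge to this point is still unrevealed, and it is open with probability at least $cu^{-sC_0}$. So $u^{sC_0+2}$ steps suffice.
\end{proof}

\subsection{Flows and a Poincar\'e inequality}
The divergence of a flow $I$ is its net outflow, and its energy is $\|I\|^2=\sum_eI_e^2$. A \emph{lattice flow} is a flow on the nearest neighbour edges of $\Z^d$, open or not. We write it as a vector field $v$, where $v_i(x)$ is the current from $x$ to $x+e_i$. Sending these currents along the paths $\mathfrak p$ gives a flow $\hat v$ on open edges. Its divergence is $(\dv v)^*$, the image of $\dv v$ under $x\mapsto x^*$. H\"older's and Young's inequalities give, for random $v$ and $p\ge2$,
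\begin{equation}\label{eq:lift}
\big(\E\|\hat v\|^p\big)^{1/p}\le C_p\Big(\sum_x\|v(x)\|_{L^{2p}(\mu)}^2\Big)^{1/2}.
\end{equation}
Let $\Gamma(S,\ell)$ be the graph formed by the open edges of length at most $\ell$ inside $S$ and by the paths $\mathfrak p_{xy}$ with $x\in S$. For a small $\eps>0$ put
\[
\us(r)=\begin{cases}c&\text{if }s>d+2,\\ (1-\eps)\frac12\beta\mathsf v_d\kappa\log r&\text{if }s=d+2,\ d\ge3,\\ (\log r)^{a-\eps}&\text{if }s=4,\ d=2.\end{cases}
\]

\begin{proposition}\label{prop:flow}
Fix $\eps$ and $C_0$, and let $r$ be large. Let $v$ be a deterministic lattice flow supported in $\Lambda_r$, with $\|v\|_\infty+r\|\nabla v\|_\infty\le C_0$. Then there is a flow $I$ on $\Gamma(\Lambda_{(1+\eps)r},r)$ with divergence $(\dv v)^*$ and
\[
\E\|I\|^2\le(\|v\|^2+\eps r^d)/\us(r).
\]
\end{proposition}

The proof, in Section \ref{sec:flows}, uses only Lemma \ref{lem:back} and \eqref{eq:lift}.

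\begin{lemma}\label{lem:poin}
Let $d=2$. W.o.p., for every square $Q\subset\Lambda_{n^p}$ of side $\rho\in[n^{1/4},n]$ and every $g$,
\[
\min_{\bar g}\sum_{x\in Q}|g(x^*)-\bar g|^2\le C\rho^2\,\us(n)^{-1}\,\cD(g;2Q).
\]
\end{lemma}

\begin{proof}
Let $r=\lfloor n^{1/10}\rfloor$. Take a probability mass function $\phi$ on $\Lambda_r$ with $\phi\le Cr^{-2}$ and $|\nabla\phi|\le Cr^{-3}$. For $y\in r\Z^2$ put $g_y=\sum_x\phi(x-y)g(x^*)$. The function $\phi(\cdot-y)-\phi(\cdot-y-re_i)$ is the divergence of the lattice flow $v(x)=e_i\sum_{j=0}^{r-1}\phi(x-y-je_i)$. Let $\mathcal X_{y,i}$ be the least energy of a flow on $\Gamma(\Lambda_{5r}(y),2r)$ with divergence $(\dv v)^*$. Proposition \ref{prop:flow} gives $\E\mathcal X_{y,i}\le C/\us(n)$, and w.o.p.
\[
|g_{y+re_i}-g_y|^2\le\mathcal X_{y,i}\,\cD(g;\Lambda_{6r}(y)).
\]
W.o.p.\ $\mathcal X_{y,i}$ equals a function of the edges in $\Lambda_{6r}(y)$ with values in $[0,u^C]$. By Hoeffding's inequality, w.o.p.\ its average over any $n^{1/10}$ or more consecutive sites of a row or column of $r\Z^2$ is at most $C/\us(n)$.

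Join two sites of $r\Z^2\cap Q$ by a horizontal and a vertical segment, apply the Cauchy--Schwarz inequality, and sum over the pairs. This gives $\min_{\bar g}\sum_y|g_y-\bar g|^2\le C(\rho/r)^2\us(n)^{-1}\cD(g;2Q)$. By \eqref{eq:crude}, replacing $g(x^*)$ by the nearest $g_y$ costs at most $r^2u^C\cD(g;2Q)$.
\end{proof}

\subsection{The Green function and the variance bound}
\begin{lemma}\label{lem:green}
There is $c_0>0$ such that, for $\lambda\in[n^{-1},n^{-3/4}]$, w.o.p.:
\begin{enumerate}
\item[(a)] if $0\in\cC$, then $G^\circ(x,0)\le u^C$ for all $x$;
\item[(b)] unless $d=2$ and $s>4$, we have $\lambda\sum_{x\in\cB}G^\circ(x,0)^2\le\eta:=u^{-c_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=G^\circ(\cdot,0)$, so that $\sum g=1/\lambda$ and $g\le g(0)$. For $t\ge0$ and $h>0$, test the equation for $g$ with $g'=\min\{(g-t)_+,h\}$. This gives $\cD(g')\le h$. In particular $g$ changes by at most $1$ across an open edge.

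Let $\Lambda$ be a dyadic cube of side about $n^p$ centred at $0$. Put $N(t)=\#\{x\in\Lambda:g(x^*)>t\}$, so that $N(t)\le u^C/(\lambda t)$. If $t\ge1/u$ and $N(t)\ge1$, tile $\Lambda$ by cubes of side $\rho$ with $2N(t)\le\rho^d\le2^{d+1}N(t)$. The function $x\mapsto g'(x^*)$ vanishes on at least half of each cube. The lattice Poincar\'e inequality and \eqref{eq:crude} yield
\begin{equation}\label{eq:level}
h^2N(t+h)\le u^C\rho^2h .
\end{equation}
Since $\rho^2\le CN(t)$, we get $N(t+h)\le N(t)/2$ for $h=u^{C'}$. After $O(u)$ such steps $N$ vanishes, so $g\le u^C$ on $\cB\cap\Lambda$. Lemma \ref{lem:explore} now gives (a).

As long as $N(t)\ge n^{1/2}$, the same halving holds with $h=u^{-2c_0}$ for a small $c_0$. For $d\ge3$ this follows from \eqref{eq:level}. For $d=2$ and $s=4$, Lemma \ref{lem:poin} replaces $u^C$ in \eqref{eq:level} by $C/\us(n)$. Thus $N(jh)\le2^{-j}u^C/\lambda+n^{1/2}$ for $j\ge1$. Splitting the sum at the level $Ch\log u$, we find
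\[
\lambda\sum_{x\in\cB\cap\Lambda}g(x)^2\le Ch\log u+\lambda n^{1/2}u^C\le\eta/2 .
\]
Finally, $\E E^\omega|Z_t|\le Ct$, so $\lambda\sum_{x\notin\Lambda}g(x)^2$ has mean at most $Cn^{2-p}$. As $p$ is arbitrary, (b) follows.
\end{proof}

For $e=\{0,z\}$ with $P(z)<1$, define
\[
Y_z=\begin{cases}\lambda\|\one_{\cB^-}G^-\delta_e\|^2&\text{if }|\zeta(z)|=1,\\ \lambda\|\one_{\cB^-}G^-\one_0\|^2+\lambda\|\one_{\cB^-}G^-\one_z\|^2&\text{if }\zeta(z)=0.\end{cases}
\]
Put $Y_z=0$ if $P(z)=1$. Then $Y_z$ is independent of $\omega_e$, and it vanishes unless $e$ touches $\mathcal C^{\infty,-}$. We always have $Y_z\le4/\lambda$. When Lemma \ref{lem:green}(b) applies, $Y_z\le4\eta$ w.o.p. Because of the deterministic bound, the exceptional events contribute $O(n^{-p})$ to all the expectations below.

\begin{proposition}\label{prop:ES}
Suppose that $\zeta(z)=e^{ik\cdot z}$ for $|z|\le n^{1/4}$, where $0\le|k|\le n^{-1/3}$, and that $\cE(1)\le u^C/n$. Then, for $\lambda\in[n^{-1},n^{-3/4}]$,
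\begin{equation}\label{eq:ES}
\lambda\|f_\lambda-1\|_0^2\le\lambda n^{-c}+C\,\E_0\sum_z\omega_{0z}\,Y_z\,b_{0z}(f_\lambda).
\end{equation}
In particular, unless $d=2$ and $s>4$,
\begin{equation}\label{eq:ES2}
\lambda\|f_\lambda-1\|_0^2\le\lambda n^{-c}+C\eta\,\Sigma_\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $Q=\Lambda_\ell$, where $\ell=n^\delta$ and $\delta$ is small. Let $m'=\E[\psi(0)\mid0\in\cB]$, and consider the centred variable
\[
F=|Q|^{-1}\sum_{x\in Q\cap\cB}(\psi(x)-m').
\]
Changing one edge changes $F$ by an amount whose square is at most
\[
2|Q|^{-1}\sum_{x\in Q\cap\cB^-}|\psi^+(x)-\psi^-(x)|^2+8|Q|^{-2}\,|Q\cap(\cB^+\triangle\cB^-)|^2 .
\]
The set $\cB^+\triangle\cB^-$ is empty for edges longer than $K$. For the other edges with $0<P<1$, its size has all moments, by quasi-locality. The Efron--Stein inequality, translation invariance and \eqref{eq:res} give
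\[
\E|F|^2\le C|Q|^{-1}+C\lambda^{-1}\sum_zP(z)\,\E\big[Y_z\,b_{0z}(\psi^+)\big].
\]

By Lemmas \ref{lem:back} and \ref{lem:explore}, with $\mu_0$-probability at least $1-n^{-c}$ the origin is connected inside $\Lambda_{3\ell}$ to every $x\in Q\cap\cB$. In that case
\[
|\psi(x)-\psi(0)|\le\sum_{e\subset\Lambda_{3\ell}}\omega_e\big(b_e(\psi)^{1/2}+|k||e|\big).
\]
The right side has second moment at most $\ell^C(\lambda+|k|^2)\le n^{-c}$. Also $|Q\cap\cB|/|Q|$ has variance at most $C/|Q|$. Hence $F$ is within $n^{-c}$ of $\mu(0\in\cB)(\psi(0)-m')$ in $L^2(\mu_0)$. This bounds the variance of $\psi(0)$ under $\mu_0$. Dividing by $m_\lambda^2\ge u^{-C}$ gives \eqref{eq:ES}.
\end{proof}

\section{Upper bounds at the critical exponent}\label{sec:upper}
In this section $s=d+2$. For large $\ell$ put $\lambda_\ell=\ell^{-2}\log^{10}\ell$.

\begin{proposition}\label{prop:upper}
The following hold as $L\to\infty$.
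\begin{enumerate}
\item[(a)] If $\zeta(z)=e^{ik\cdot z}$ for $|z|\le L$ and $\zeta(z)=1$ otherwise, then
\[
J_{\lambda_L}\le\begin{cases}(1+o(1))\frac12\beta\mathsf v_d\kappa\,|k|^2\log L&\text{if }d\ge3,\\ |k|^2(\log L)^{a+o(1)}&\text{if }d=2.\end{cases}
\]
\item[(b)] If $\zeta(z)=1$ for $|z|\le L$, then $J_{\lambda_L}\le(\log L)^{a-1+o(1)}\,\cE(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the cost of one edge.} Let
\[
\mathcal H_\ell(g)=\sum_{\{x,y\}:|x-y|\le\ell}\omega_{xy}|g(x)-g(y)|^2+2\lambda_\ell\|g\|^2,
\]
and define
\begin{align*}
\bar\kappa(\ell)&=\sup_{|z|>\ell,\,|\vartheta|=1}\E\min_g\big\{\mathcal H_\ell(g)+|1-g(0)+\vartheta g(z)|^2\big\}\le1,\\
\bar\kappa'(\ell)&=\sup_{|z|>\ell,\,|\vartheta|=1}\E\min_g\big\{\mathcal H_\ell(g)+|1-g(0)|^2+|\vartheta-g(z)|^2\big\}\le2 .
\end{align*}
Consider a model with connection probabilities at most $P$, a mass $\lambda\le\lambda_\ell$, and a twist equal to $e^{ik\cdot y}$ for $|y|\le\ell$. Multiplying a test function by $e^{-ik\cdot x}$ removes the twist from the edges of length at most $\ell$. The minimizers above depend only on $\omega^{\le\ell}$, so the longer edges contribute at most $C\ell^{-2}\|g\|^2\le\lambda_\ell\|g\|^2$ in conditional mean. Hence, for $|z|>\ell$,
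\begin{equation}\label{eq:cost}
\E\cK_z(1)\le\bar\kappa(\ell)\,|1-\zeta(z)|^2\ \text{ if }|\zeta(z)|=1,\qquad\E\cK_z(1)\le\bar\kappa'(\ell)\ \text{ if }\zeta(z)=0 .
\end{equation}

\emph{Step 2: adding edges.} Take the twist in (a). Start from $\omega^{\le\ell_0}$ with $\ell_0$ a large constant, for which $J\le C|k|^2$. Raise the remaining probabilities from $0$ to $P(z)$ in order of length. While raising $P(z)$, use the mass $\lambda_{\min(|z|,L)}$. Lowering the mass between two steps can only decrease $J$.

At each stage $J\le\cE(1)\le C|k|^2\log\min(|z|,L)$. So the terms $C_\eps J/\lambda$ in Lemma \ref{lem:edge}(b) add up to at most $C_\eps|k|^2$. For $|z|>L$ we have $\cK_z(1)=0$. Therefore
\begin{equation}\label{eq:flowup}
J_{\lambda_L}\le C_\eps|k|^2+\frac{1+\eps}2\sum_{\ell_0<|z|\le L}P(z)(k\cdot z)^2\,\bar\kappa(|z|/2).
\end{equation}
The same bound holds for the twist $e^{ik\cdot z}$ on all edges if $L=1/|k|$, because the edges longer than $L$ then add at most $CL^{-2}$. Note that $\sum_{|z|\le L}P(z)(k\cdot z)^2\sim\beta\mathsf v_d|k|^2\log L$.

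For (b), start from the edges with $\zeta=1$, for which $J=0$, and add the others at mass $\lambda_L$. Since $\sum_{|z|>L}P(z)=o(\lambda_L)$, we get $J_{\lambda_L}\le C(\bar\kappa(L)+\bar\kappa'(L))\,\cE(1)$.

It remains to prove that $\limsup\bar\kappa\le\kappa$ for $d\ge3$, and that $\bar\kappa(\ell)+\bar\kappa'(\ell)\le(\log\ell)^{a-1+o(1)}$ for $d=2$.

\emph{Step 3: $d\ge3$.} Let $c_M(x)$ be the least value of $\cD(g)$ over functions supported in $\Lambda_M(x)$ with $g(x)=1$. Combining the minimizers at $0$ and at $z$ bounds the minimum in $\bar\kappa(\ell)$ by $(1+1/c_M(0)+1/c_M(z))^{-1}+o(1)$, in probability as $\ell\to\infty$. The variables $c_M(0)$ and $c_M(z)$ are asymptotically independent, and $c_M(0)\downarrow1/\sR$ as $M\to\infty$. Thus $\limsup\bar\kappa\le\kappa$.

\emph{Step 4: $d=2$.} Fix $\gamma\in(a,1)$ and a small $\eps$. Let $S(q)$ be $J_{\lambda_{1/|q|}}$ for the twist $e^{iq\cdot z}$ on all edges. We prove by induction on $1/|q|$ that, for a large constant $C_*$ and all small $q$,
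\begin{equation}\label{eq:indup}
S(q)\le1/w(q),\qquad\text{where }w(q):=\big(C_*|q|^2\log^\gamma(1/|q|)\big)^{-1}.
\end{equation}
The error terms below do not depend on $C_*\ge1$.

Suppose that \eqref{eq:indup} holds on $\mathcal U=\{\ell^{-1+\eps}\le|q|\le\ell^{-\eps}\}$, and put
\[
\mathcal R=\int_{\mathcal U}w(q)\frac{dq}{4\pi^2}=\frac{(1-\eps)^{1-\gamma}-\eps^{1-\gamma}}{2\pi C_*(1-\gamma)}\,\log^{1-\gamma}\ell .
\]
Let $\psi^q$ be the field $\psi$ for the graph $\omega^{\le\ell}$, the twist $e^{iq\cdot z}$ and the mass $\lambda_{1/|q|}$. By \eqref{eq:J}, $\cE(\psi^q)\le S(q)$ and $\E|\psi^q(0)-1|^2\le C\log^{-9}\ell$. For $|\alpha|,|\alpha'|\le1$ and $|z|>\ell$ define
\[
g(x)=\frac1{\mathcal R}\int_{\mathcal U}w(q)\,(\alpha+\alpha'e^{-iq\cdot z})\,e^{iq\cdot x}\,\psi^q(x)\,\frac{dq}{4\pi^2}.
\]
The Fourier transform of the probability density $w\one_{\mathcal U}/(4\pi^2\mathcal R)$ is $1+O(\ell^{-\eps/2})$ at points $|y|\le\ell^{\eps/2}$. It is $O(\ell^{-\eps/2})$ at points $|y|\ge\ell/2$, by the decay of the Bessel function. Hence, for $|y|\le\ell^{\eps/2}$,
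\[
\E|g(y)-\alpha|^2+\E|g(y+z)-\alpha'|^2\le C\log^{-9}\ell .
\]
Stationarity and Parseval's identity give
\[
\E\mathcal H_\ell(g)\le\frac1{\mathcal R^2}\int_{\mathcal U}w^2\,|\alpha+\alpha'e^{-iq\cdot z}|^2\,(S+2\lambda_\ell)\,\frac{dq}{4\pi^2}\le\frac{|\alpha|^2+|\alpha'|^2+o(1)}{\mathcal R}.
\]
The choice $(\alpha,\alpha')=(1,\vartheta)$ shows that $\bar\kappa'(\ell)\le3/\mathcal R+C\log^{-9}\ell$.

For $\bar\kappa$ we take $(\alpha,\alpha')=(\frac12,-\frac12\bar\vartheta)$, and gain a factor $\theta^2$ as follows. Let $t=\log\ell$, and call $y$ live if its cluster in $\omega^{\le t^4}$ leaves $\Lambda_t(y)$. This has probability at most $\theta+o(1)$. Translate the minimum in the definition of $\bar\kappa$ to the pair $(y,y+z)$, and average over $|y|\le\ell^{\eps/2}$.
\begin{itemize}
\item If one endpoint is not live, use a multiple of the indicator of its cluster in $\omega^{\le t^4}$ as test function. The expected cost is $O(t^{-6})$.
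\item If both endpoints are live, use $g$. By finite range dependence, the fraction of such $y$ is at most $\theta^2+o(1)$, outside an event of probability $\ell^{-c}$. On that event, bound the minimum by $1$.
\end{itemize}
We conclude that
\[
\bar\kappa(\ell)\le\frac{\theta^2+o(1)}{2\mathcal R}+C\log^{-6}\ell\le(1+\eps')\,\pi\theta^2C_*(1-\gamma)\log^{\gamma-1}\ell+C\log^{-6}\ell
\]
for $\ell\ge\ell_0/2$, where $\eps'\to0$ as $\eps\to0$ and $\ell_0\to\infty$.

Insert this in \eqref{eq:flowup} with $k=q$ and $L=1/|q|$. Only frequencies $|q'|\ge2|q|$ are needed, and we obtain
\[
S(q)\le C|q|^2+(1+\eps'')\,\frac{\pi^2\beta\theta^2}2\,\frac{1-\gamma}\gamma\,\frac1{w(q)},
\]
with $\eps''$ as small as we wish. Since $\gamma>a$, the coefficient of $1/w(q)$ is less than one. The induction closes when $C_*$ is large. It gives $\bar\kappa(\ell)+\bar\kappa'(\ell)\le C\log^{\gamma-1}\ell$, and we let $\gamma\downarrow a$.
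\end{proof}

\section{Control of the short steps}\label{sec:short}
Let $L=n^{1/2}u^{-A}$, where $A$ is a large constant. In this section
\[
\zeta(z)=\begin{cases}e^{ik\cdot z}&\text{if }|z|\le L,\\1&\text{otherwise,}\end{cases}\qquad\text{where }u^{-2}\le n|k|^2\le u .
\]
Thus $\cE(1)\le Cu^2/n$. All estimates are uniform in $k$.

If $d=2$ and $s>4$, we replace $\omega$ by $\omega^{\le L_0}$ throughout, where $L_0=n^{1/2-4\delta}$. The constant $\delta\in(0,1/100)$ is chosen so that $nL_0^{2-s}\le n^{-\delta}$.

\begin{proposition}\label{prop:short}
There are constants $A$ and $A'$ such that, for $\lambda'=u^{A'}/n$, $M=u^{-10}$ and large $n$,
\[
n(\Sigma_{\lambda'}-\Sigma_{1/n})+n\,\cE_0(h_{\lambda',M})+\|\psi_{\lambda'}-1\|_0^2\le u^{-10}.
\]
\end{proposition}

\begin{proof}
The exponents written $u^C$ below do not depend on $A$ or $A'$.

\emph{Step 1: truncation.} Let $\lambda'\in[1/n,L^{-2}]$. By \eqref{eq:J}, $\E|\psi_{\lambda'}(0)-1|^2\le Cu^2/(n\lambda')$. Let $|z|\le L$ and $P(z)<1$. If $0\in\mathcal C^{\infty,+}$, then $0$ or $z$ lies in $\mathcal C^{\infty,-}$. So by Lemmas \ref{lem:edge}(a) and \ref{lem:green}(a), w.o.p.\ on this event
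\[
|\psi^+(0)-1|\le u^C\big(|k|L+|\psi^-(0)-1|+|\psi^-(z)-1|\big).
\]
If $P(z)=1$, then $\psi^+=\psi$. Lemma \ref{lem:trunc} and Chebyshev's inequality now give a constant $C_1$ such that, for $M\le1$,
\begin{equation}\label{eq:excess}
n\,\cE_0(h_{\lambda',M})\le u^{C_1}/(n\lambda'M^2).
\end{equation}
This handles the second and third terms in the proposition once $A'$ is large and $2A\ge A'$.

\emph{Step 2: pivotal edges.} Call $e=\{0,z\}$ pivotal if exactly one of its endpoints lies in $\mathcal C^{\infty,-}$. Let $\mathcal F$ be the finite cluster of the other endpoint in $\omega^-$. At any mass $\lambda'$, the test function $\one_{\mathcal F}$ shows that
\[
1/\varrho_e\le\lambda'|\mathcal F|+|k|^2\sum_{e'\subset\mathcal F,\ |e'|\le L}\omega_{e'}|e'|^2 .
\]
By \eqref{eq:rank}, $b_e(\psi^+)\le4/\varrho_e^2$. Lemma \ref{lem:explore} therefore gives, for $\lambda'\ge1/n$,
\begin{equation}\label{eq:piv}
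\E\big[b_e(\psi_{\lambda'}^+);\ e\text{ pivotal}\big]\le u^C\big(\lambda'^2+|k|^4L^2\big).
\end{equation}

\emph{Step 3: a recursion, when $d\ge3$ or $s=4$.} Let $\lambda\ge1/n$ and $\lambda'=u^{A'}\lambda\le L^{-2}$. Take $M^2=u^{C_1+20}/(n\lambda')$ and $h=h_{\lambda',M}$. Then $n\cE_0(h)\le u^{-20}$ and $|k|L\le M$, so
\[
b_e(\psi_{\lambda'})\le18M^2+2b_e(h)\qquad\text{for every edge }e .
\]
Now consider $G$ and $Y_z$ at mass $\lambda$. If both endpoints of $e$ lie in $\mathcal C^{\infty,-}$, then w.o.p.\ $\varrho_e\le u^C$. By \eqref{eq:rank}, this gives $Y_z\le u^C\lambda\sum_{x\in\mathcal C^{\infty,+}}b_e(G^+\one_x)$. By translation invariance,
\[
\E\sum_z\omega_{0z}\sum_{x\in\cC}b_{0z}(G\one_x)=2\,\E\big[\langle G\one_0,HG\one_0\rangle;0\in\cC\big]\le2\,\E[G(0,0);0\in\cC]\le u^C .
\]
Combining this with \eqref{eq:piv} and $Y_z\le4\eta$, we get
\[
\E_0\sum_z\omega_{0z}Y_z\,b_{0z}(\psi_{\lambda'})\le u^C\big(M^2\lambda+\lambda'^2+|k|^4L^2\big)+C\eta\,\cE_0(h)\le Cu^{-20}/n,
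\]
provided that $A'$ is large and $2A\ge A'$. Fix such an $A'$.

In \eqref{eq:ES} write $f_\lambda=(f_\lambda-f_{\lambda'})+\psi_{\lambda'}/m_{\lambda'}$, where $m_{\lambda'}\ge\frac12$. By \eqref{eq:var},
\[
\frac{d\Sigma_\lambda}{d\log\lambda}\le C\eta\,\big(\Sigma_{u^{A'}\lambda}-\Sigma_\lambda\big)+Cu^{-20}/n .
\]
Put $\Delta_i=n(\Sigma_{u^{iA'}/n}-\Sigma_{1/n})$, which is at most $Cu^2$. Integrating gives
\[
\Delta_i\le CiA'\log u\,\big(\eta\Delta_{i+1}+u^{-20}\big)\qquad\text{whenever }(i+1)A'\le2A .
\]
Recall that $\eta=u^{-c_0}$. If $A$ is large enough to allow $25/c_0$ iterations, then $\Delta_1\le u^{-19}$, as required.

\emph{Step 4: $d=2$ and $s>4$.} Fix $A'$ as in Step 1 and take $A=A'$. We show that the right side of \eqref{eq:ES} is at most $n^{-1-c}$ for $\lambda\in[1/n,u^{A'}/n]$. By \eqref{eq:var} this finishes the proof.

W.o.p.\ $Y_z\le u^C$, by Lemma \ref{lem:green}(a). So the pivotal edges are handled by \eqref{eq:piv}, which now holds with $L_0$ in place of $L$. It suffices to show that w.o.p.\ $Y_z\le n^{-c}$ when $0,z\in\mathcal C^{\infty,-}$.

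Work in $\omega^-$. All its edges carry the twist $e^{ik\cdot y}$, so $Y_z\le\lambda\|g\|^2$ for $g=G^\circ(\one_0-\one_z)$. This function is supported on the infinite cluster, and w.o.p.\ both $|g|$ and $\cD(g)+\lambda\|g\|^2$ are at most $u^C$. Put
\[
E(r)=\cD(g;\Lambda_r^c)+\lambda\sum_{x\notin\Lambda_r}g(x)^2,\qquad V(x)=\sum_y\omega_{xy}|x-y|^2 .
\]
Let $n^{1/2-3\delta}\le r\le n^{1/2-\delta}$ and $\mathcal A=\Lambda_{5r}\setminus\Lambda_{2r}$. We claim that, w.o.p., there is a constant $\bar g$ with $|\bar g|\le u^C$ and
\begin{equation}\label{eq:wp}
\sum_{x\in\mathcal A\cap\cC}V(x)|g(x)-\bar g|^2\le Cr^2\,\cD(g;\Lambda_{6r}\setminus\Lambda_r).
\end{equation}
Cover $\mathcal A$ by disjoint squares $Q$ of side $\rho=n^{1/2-7\delta/2}$. Since $s>4$ and $L_0=n^{-\delta/2}\rho$, Bernstein's inequality gives $\sum_{x\in Q}V(x)\le C\rho^2$ w.o.p. Effective resistances in a lattice square of side $3\rho$ are $O(u)$. With Lemma \ref{lem:explore} and \eqref{eq:crude}, this gives $|g(x)-g(y^*)|^2\le u^C\cD(g;5Q)$ for $x\in Q\cap\cC$ and $y\in Q$. So the left side of \eqref{eq:wp} is at most
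\[
C\sum_Q\sum_{y\in Q}|g(y^*)-\bar g|^2+\rho^2u^C\,\cD(g;\Lambda_{6r}\setminus\Lambda_r).
\]
Applying Lemma \ref{lem:poin} to a bounded number of overlapping squares of side $r/4$ proves the claim.

Let $\chi\in[0,1]$ vanish on $\Lambda_{3r}$, equal $1$ outside $\Lambda_{4r}$, and have Lipschitz constant $C/r$. Test the equation for $g$ with $\chi g+(1-\chi)\bar g$, which takes equal values at $0$ and $z$. The Cauchy--Schwarz inequality and \eqref{eq:wp} give
\[
E(6r)\le C\big(E(r)-E(6r)\big)+\lambda r^2u^C .
\]
Thus $E(6r)\le\frac C{C+1}E(r)+n^{-\delta}$. Iterating $c\log n$ times yields $E(n^{1/2-\delta})\le n^{-c}$. Since $|g|\le u^C$, we conclude that $\lambda\|g\|^2\le n^{-c}$.
\end{proof}

From now on $A$ and $A'$ are fixed as in Proposition \ref{prop:short}, and we write $\Sigma(k)$ for $\Sigma_{1/n}$.

\begin{proposition}\label{prop:value}
If $s>d+2$, then $\Sigma(k)\ge c|k|^2$. If $s=d+2$, then $\Sigma(k)=(1+o(1))\frac12\sigma_n^2|k|^2$, where $\sigma_n$ does not depend on $k$ and
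\[
\sigma_n^2=\frac{\beta\mathsf v_d\kappa}{2\theta}\,u\quad(d\ge3),\qquad\sigma_n^2=u^{a+o(1)}\quad(d=2).
\]
\end{proposition}

\begin{proof}
\emph{Upper bound for $s=d+2$.} By \eqref{eq:var}, $\theta\Sigma(k)\le(1+o(1))J_{\lambda_L}$. Apply Proposition \ref{prop:upper}(a), noting that $\log L\sim u/2$.

\emph{Lower bound.} Let $F(x)=e^{ik\cdot x}f_{\lambda'}(x)$ with $\lambda'=u^{A'}/n$. On edges of length at most $L$ we have $|F(x)-F(y)|^2=b_{xy}(f_{\lambda'})$. Moreover $\E F(x^*)=e^{ik\cdot x}\,\E F(0^*)$, and $\E F(0^*)\to1$ because $\|f_{\lambda'}-1\|_0\to0$.

Take $r=L$ if $s=d+2$, and $r=n^{1/4}$ otherwise. Let $\phi$ be a smooth function with values in $[0,1]$, supported in $(-1,1)^d$, whose average over this cube is larger than $1-\eps$. Apply Proposition \ref{prop:flow} to $v(x)=\phi(x/r)k/|k|$. We may discard the part of $I$ outside $\cC$. Then
\[
\sum_{x,i}v_i(x)\big(F((x+e_i)^*)-F(x^*)\big)=\sum_eI_e\nabla_eF .
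\]
As $|k|r\to0$, the mean of the left side has modulus $(1+o(1))|k|\sum_x\phi(x/r)$. W.o.p.\ $I$ is supported in $\Lambda_{(1+2\eps)r}$. By the Cauchy--Schwarz inequality, the mean of the right side is therefore at most $(\E\|I\|^2)^{1/2}(|\Lambda_{(1+2\eps)r}|\,\theta\Sigma_{\lambda'})^{1/2}+O(n^{-p})$ in modulus. Hence
\[
\theta\Sigma_{\lambda'}\ge(1-C\eps)\,\us(r)\,|k|^2 .
\]
By Proposition \ref{prop:short}, $\Sigma_{\lambda'}-\Sigma(k)\le u^{-8}|k|^2$. This proves everything except that, for $d=2$ and $s=4$, the ratio $\Sigma(k)/|k|^2$ is asymptotically independent of $k$.

\emph{Isotropy in the plane.} For a vector $k$ and a field $\chi$, consider the quadratic form
\[
\mathcal N(k,\chi)=\tfrac12\E_0\sum_z\omega_{0z}\big|ik\cdot z\,\one_{\{|z|\le L\}}+\chi(z)-\chi(0)\big|^2 .
\]
If $|\chi|\le Cu^{-8}$, Taylor expansion of $\zeta$ gives
\[
\big|\cE_0(1+\chi)^{1/2}-\mathcal N(k,\chi)^{1/2}\big|\le C|k|\sqrt u\,\big(|k|L+u^{-8}\big)=o(|k|).
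\]
Using a multiple of $1+\chi$ as a test field, we get $\Sigma(k)\le(1+o(1))\mathcal N(k,\chi)$. For $\chi_k=\mathsf T_{u^{-10}}(\psi_{\lambda'}-1)$, Proposition \ref{prop:short} gives the converse bound $\mathcal N(k,\chi_k)\le(1+o(1))\Sigma(k)$.

Let $k^\perp$ be $k$ rotated by a right angle, so that $\Sigma(k^\perp)=\Sigma(k)$. Any other admissible vector has the form $k'=\alpha k+\alpha'k^\perp$ with $|\alpha|,|\alpha'|\le u^2$, and then $k'^\perp=-\alpha'k+\alpha k^\perp$. Use the test fields $\alpha\chi_k+\alpha'\chi_{k^\perp}$ and $-\alpha'\chi_k+\alpha\chi_{k^\perp}$ for these two vectors, and add. The cross terms cancel, so
\[
2\Sigma(k')\le(1+o(1))(\alpha^2+\alpha'^2)\cdot2\Sigma(k).
\]
Exchanging $k$ and $k'$ gives the reverse inequality. We may thus take $\sigma_n^2=2n\Sigma(e_1/\sqrt n)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The case $s>d+2$}
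Take $R_n=\sqrt n$. By \cite{KV,DFGW} and lattice symmetry, $Z_{nt}/\sqrt n$ converges under the annealed law to $\sigma$ times a standard Brownian motion, for some $\sigma\ge0$. The annealed probability of a jump longer than $L$ before time $Tn$ is at most $CTn^{-c}$. When $d=2$, the same holds with $L_0$ in place of $L$.

For $k=\xi/\sqrt n$ it follows that $m_{1/n}\to1/(1+\sigma^2|\xi|^2/2)$, that is, $n\Sigma(k)\to\sigma^2|\xi|^2/2$. Proposition \ref{prop:value} shows that $\sigma>0$. By Proposition \ref{prop:short} and Lemma \ref{lem:crit}, the rescaled sum of the short steps converges for a.e.\ $\omega$. For $d=2$ the lemma is applied to the walks on $\omega^{\le L_0}$. Its proof is unchanged, and by Lemma \ref{lem:explore} the origin is almost surely in the infinite cluster of this graph for all large $n$.

Finally, $\sum_nn^{-c}<\infty$. So for a.e.\ $\omega$ the quenched probability of a longer jump tends to zero, and $Z_{nt}/\sqrt n$ has the same limit. In this case put $\sigma_n=\sigma$.

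\subsection{The case $s=d+2$}
Take $R_n=\sigma_n\sqrt n$ and $L'=R_n/\log u$. We split the steps into short ones ($|z|\le L$), intermediate ones ($L<|z|\le L'$) and long ones ($|z|>L'$). By Propositions \ref{prop:short} and \ref{prop:value} and Lemma \ref{lem:crit}, the rescaled sum of the short steps converges to standard Brownian motion for a.e.\ $\omega$.

For the other steps we use two twists. The \emph{intermediate twist} is $e^{ik\cdot z}$, with $k=\xi/R_n$, on intermediate steps and $1$ elsewhere. The \emph{killing twist} is $0$ on long steps and $1$ elsewhere. For both of them $\cE(1)\le u^{o(1)}R_n^{-2}=u^{-a+o(1)}/n$. By Proposition \ref{prop:upper}(b) and \eqref{eq:var}, both $nJ_{\lambda_L}$ and $n\Sigma_{\lambda_L}$ are at most $u^{-1+o(1)}$. Since $\log(n\lambda_L)=O(\log u)$, \eqref{eq:ES2} and \eqref{eq:var} give
\begin{equation}\label{eq:sum}
\|f_{1/n}-1\|_0^2+n(\Sigma_{\lambda_L}-\Sigma_{1/n})\le u^{-1-c_0/2}.
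\end{equation}
The right side is summable over $n=2^j$.

\emph{Long steps.} For the killing twist, $\psi_{1/n}(0)$ is the quenched probability that no long step occurs before an independent exponential time of mean $n$. We have $m_{1/n}\to1$, so \eqref{eq:sum} shows that $\psi_{1/n}(0)\to1$ almost surely. The quenched probability of a long step before time $Tn$ is at most $e^T(1-\psi_{1/n}(0))$, and so it tends to zero.

\emph{Intermediate steps.} We verify \eqref{eq:crit} with $\lambda'=\lambda_L$ and $M=\delta$. Its first term is bounded by \eqref{eq:sum}. Its third term is at most $CJ_{\lambda_L}/\lambda_L\le u^{-10}$. For the second term, note that $|1-\zeta|\le|\xi|/\log u\to0$. By Lemma \ref{lem:edge}(a), distinguishing whether or not $G^{\circ,-}(0,z)\le1$,
\[
\mu\big(|\psi^+(0)-1|>\delta\big)\le C\,\E G^\circ(0,z)+C\delta^{-2}u^{-10}
\]
for intermediate $z$ and large $n$. We have $\sum_zG^\circ(0,z)=1/\lambda_L$, and $P(z)|z|^2\le CL^{-2}$ for $|z|>L$. Lemma \ref{lem:trunc} therefore gives
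\[
n\,\cE_0(h_{\lambda_L,\delta})\le Cn|k|^2\big(L^{-2}/\lambda_L+\delta^{-2}u^{-10}\log u\big)=O(u^{-9}).
\]
Since $n\Sigma_{1/n}\to0$, Lemma \ref{lem:crit} applies with $\sigma=0$. The rescaled sum of the intermediate steps tends to zero for a.e.\ $\omega$.

\subsection{The final step}
In all cases we have shown that, for a.e.\ $\omega$, $Z_{nt}/(\sigma_n\sqrt n)$ converges to standard Brownian motion along $n=2^j$. For $2^{j-1}<n\le2^j$ define $\sigma_n=\sigma_{2^j}$. Brownian scaling extends the convergence to all $n$.

By the ergodic theorem, the number of jumps of $Z$ up to time $t$ is almost surely $(1+o(1))\,t\,\E_0\deg(0)$. As the limit is continuous, the convergence passes to the jump chain $X$, with $D_n=\sigma_n^2/\E_0\deg(0)$. Proposition \ref{prop:value} gives the stated form of $D_n$; in case (ii) we replace it by its asymptotic equivalent. The positivity of $\kappa$ is checked in the next section. \qed

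\section{Proof of Proposition \ref{prop:flow}}\label{sec:flows}
If $s>d+2$, take $I=\hat v$ and use \eqref{eq:lift}. From now on $s=d+2$.

\subsection{Sending current through long edges}
Fix $M\ge K$. Call $x$ \emph{attached} if it is connected to $x^*$ in $\Gamma(\Lambda_M(x),M)$. This is a quasi-local property, determined by $\omega^{\le M}$, and its probability $\theta_M$ increases to $\theta$ as $M\to\infty$.

Let $\Z^d_+$ be the set of lexicographically positive vectors. For $z\in\Z_+^d$, let $\sR_z(x)$ be the effective resistance between $x$ and $x+z$ in $\Gamma(\Lambda_{5|z|}(x),|z|/2)$.

We use weights $w_z(x)\in[0,1]$ that are a fixed function of the values at $x$ and $x+z$ of a quasi-local family determined by $\omega^{\le M}$. We require that $w_z(x)=0$ unless $x$ and $x+z$ are attached, and that $\liminf_{|z|\to\infty}\E w_z>0$. A function $\mathsf c>0$ with the lattice symmetries is \emph{admissible at} $z\in\Z^d_+$ if
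\[
\mathsf c(z)\,\E\big[w_z(0)^2(1+\sR_z(0))\big]\le P(z)\,(\E w_z)^2 .
\]
For fixed $\eps>0$ put $\sigma(r)=\frac1{2d}\sum_{r^\eps\le|z|\le r^{1-\eps}}\mathsf c(z)|z|^2$.

\begin{lemma}\label{lem:route}
Let $v$ be a deterministic lattice flow. Let $\chi_j\ge0$ be finitely many functions with $\sum_j\chi_j\le1$, such that $v^j=\chi_jv$ is supported in a cube of side $Cr_j$, where $r_j\ge r_0$. Suppose that $\mathsf c$ is admissible whenever $r_j^\eps\le|z|\le r_j^{1-\eps}$ for some $j$. Then there is a flow $I$ with divergence $(\dv\sum_jv^j)^*$ and
\[
(\E\|I\|^2)^{1/2}\le\Big(\sum_j\sum_x\frac{\chi_j(x)|v(x)|^2}{\sigma(r_j)}\Big)^{1/2}+C\sum_jr_j^{d/2-\eps/4}\big(\|v^j\|_\infty+r_j\|\nabla v^j\|_\infty\big).
\]
It is supported on $\Gamma(S,\max_jr_j^{1-\eps})$, where $S$ is the union of the $Cr_j^{1-\eps}$-neighbourhoods of the supports of the $v^j$. The constants $C$ and $r_0$ do not depend on $\mathsf c$.
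\end{lemma}

\begin{proof}
Let $\alpha_j(z)=\mathsf c(z)/\sigma(r_j)$ for $r_j^\eps\le|z|\le r_j^{1-\eps}$, and $\alpha_j(z)=0$ otherwise. By symmetry,
\begin{equation}\label{eq:id}
\sum_{z\in\Z_+^d}\alpha_j(z)\,z\otimes z=\mathrm{Id}.
\end{equation}
To each oriented edge $e=(x,x+z)$ with $z\in\Z^d_+$, whether open or not, assign the current
\[
\Theta_e=\frac{w_z(x)}{\E w_z}\sum_j\alpha_j(z)\,v^j(x)\cdot z .
\]
These currents depend only on $\omega^{\le M}$.

\emph{Moving $\Theta$ onto open edges.} Let $\one_e$ be the unit flow along $e$, and let $i_e$ be the unit current flow that realizes $\sR_z(x)$. Put
\[
I'=\sum_e\frac{\Theta_e}{P(z)}\Big[\omega_e\one_e-(\omega_e-P(z))\,i_e\Big].
\]
This flow uses only open edges, and $\dv I'=\dv\Theta$. Its terms are orthogonal in mean. Indeed, if $e'\ne e$ is not longer than $e$, then the term of $e'$ neither uses $e$ nor depends on $\omega_e$. Its product with the term of $e$ is therefore $\omega_e-P(z)$ times a variable independent of $\omega_e$. By admissibility, Jensen's inequality and \eqref{eq:id},
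\[
\E\|I'\|^2\le\sum_e\frac{\E[\Theta_e^2(1+\sR_z(x))]}{P(z)}\le\sum_{x,z}\frac1{\mathsf c(z)}\sum_j\chi_j(x)\,\alpha_j(z)^2\,(v(x)\cdot z)^2=\sum_j\sum_x\frac{\chi_j(x)|v(x)|^2}{\sigma(r_j)} .
\]

\emph{Correcting the divergence.} We treat each $j$ separately. Write $r=r_j$ and $\mathcal V=r^{d/2}(\|v^j\|_\infty+r\|\nabla v^j\|_\infty)$, and measure flows by $(\E\|\cdot\|^2)^{1/2}$. Fix $z$ with $\alpha_j(z)>0$. Apart from the factor $\alpha_j(z)$, the edges $(x,x+z)$ carry the currents $v^j(x)\cdot z+\varphi(x)$, where
\[
\varphi(x)=\big(w_z(x)/\E w_z-1\big)\,v^j(x)\cdot z .
\]
We make three corrections.
\begin{enumerate}
\item Move each source and sink from the attached vertex $x$ to $x^*$, along a path in $\Gamma(\Lambda_M(x),M)$. As in \eqref{eq:lift}, this costs $C|z|\mathcal V$. The remaining corrections are lattice flows, which we lift by \eqref{eq:lift}.
\item Remove the divergence $\varphi-\varphi(\cdot-z)$. Let $\bar\varphi$ be the moving average of $\varphi$ over cubes of side $|z|^{1/2}$. Then $\varphi-\bar\varphi$ is the divergence of a lattice flow bounded by $C|z|^{3/2}\|v^j\|_\infty$. Also $\bar\varphi-\bar\varphi(\cdot-z)$ is the divergence of a lattice flow whose values are sums of at most $d|z|$ values of $\pm\bar\varphi$. By quasi-locality, $\bar\varphi(x)$ has variance at most $C|z|\|v^j\|_\infty^2$. It is centred and bounded by $C|z|\|v^j\|_\infty$, so its $L^4$ norm is at most $C|z|^{3/4}\|v^j\|_\infty$. The total cost is $C|z|^{7/4}\mathcal V$.
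\item Send the current $v^j(x)\cdot z$ from $x$ to $x+z$ along the translate of a fixed monotone lattice path. The resulting lattice flow is $(z\otimes z)v^j+O(|z|^3\|\nabla v^j\|_\infty)$. By \eqref{eq:id}, its sum against $\alpha_j(z)$ differs from $v^j$ by a flow of norm at most $Cr^{-\eps}\mathcal V$.
\end{enumerate}
Since $\sum_z\alpha_j(z)|z|^2=d$ and $|z|\ge r^\eps$, the corrections together cost at most $Cr^{-\eps/4}\mathcal V$.
\end{proof}

Apply the lemma with a single $j$, $\chi_j\equiv1$ and $r_j=r$. We see that Proposition \ref{prop:flow} follows once we find $\mathsf c$, admissible for all large $z$, with $\sigma(r)\ge\us(r)$ for large $r$. Here the parameter $\eps$ of this section may be taken much smaller than the one in $\us$.

\subsection{Dimension at least three}
Let $\nu_x$ be the uniform measure on $\Lambda_N(x)$, where $N\le M$. There is a lattice flow of energy at most $CN^{2-d}$ from $\nu_0$ to infinity. For large $z$ there is also one from $\nu_0$ to $\nu_z$ inside $\Lambda_{2|z|}$, with the same bound. By \eqref{eq:lift}, $\cC$ is transient, so $\kappa>0$.

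Let $\mathsf r_M(x)$ be the least energy of a flow on $\Gamma(\Lambda_M(x),M)$ with divergence $\one_x-\nu_x^*$. It is infinite unless $x$ is attached. Take
\[
w_z(x)=\big(1+\mathsf r_M(x)+\mathsf r_M(x+z)\big)^{-1}.
\]
Combine the two local flows with the lifted flow from $\nu_0$ to $\nu_z$. The two local flows are disjoint with probability tending to one, so as $|z|\to\infty$,
\[
\E\big[w_z(0)^2(1+\sR_z(0))\big]^{1/2}\le(\E w_z)^{1/2}+CN^{1-d/2}+o(1).
\]
Moreover $\E w_z\to\E(1+\mathsf r_M(0)+\mathsf r_M')^{-1}$, where $\mathsf r_M'$ is an independent copy of $\mathsf r_M(0)$.

As $M\to\infty$, $\mathsf r_M(0)$ decreases to the infimum of the energy over finitely supported flows. This equals the infimum over all flows, because free and wired currents on $\cC$ agree. Indeed, by \cite[Theorem 7.3]{BLPS} this is equivalent to the equality of the free and wired uniform spanning forests. Both forests are stationary and have only infinite trees. The expected number of open edges leaving $\Lambda_r$ is $o(r^d)$, so both have mean degree two under $\mu_0$. The free forest dominates the wired one, so they coincide.

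Consequently $\lim_M\mathsf r_M(0)^{1/2}$ is at most $\sR^{1/2}$ plus the norm of the lifted flow from $\nu_0$ to infinity. This norm tends to zero in probability as $N\to\infty$. Choosing first $N$ and then $M$ large, we find that $\mathsf c(z)=(1-\eps)\kappa P(z)$ is admissible for all large $z$. Then $\sigma(r)\ge(1-4\eps)\frac12\beta\mathsf v_d\kappa\log r$ for large $r$, as required.

\subsection{Dimension two}
Fix $\gamma\in(0,a)$, and take $M$ so large that
\[
\tau:=\frac2{\pi^2\beta\theta_M^2}\,\frac\gamma{1-\gamma}<1 .
\]
Let $w_z(x)$ be the indicator that $x$ and $x+z$ are both attached, so that $\E w_z\to\theta_M^2$. We prove by induction on $|z|$ that, for a large constant $C_*$ and all $|z|\ge r_0^\eps$,
\begin{equation}\label{eq:indlow}
\E\big[w_z(0)(1+\sR_z(0))\big]\le C_*\log^{1-\gamma}|z| .
\end{equation}
For $r_0$ large, \eqref{eq:indlow} at $z$ makes $\mathsf c(z)=(1-\eps)\theta_M^4P(z)/(C_*\log^{1-\gamma}|z|)$ admissible at $z$. For this choice,
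\begin{equation}\label{eq:sig}
\sigma(r)\ge(1-\eps')\,\frac{\pi\beta\theta_M^4}{2C_*\gamma}\,\log^\gamma r\qquad(r\ge r_0),
\end{equation}
where $\eps'\to0$ as $\eps\to0$ and $r_0\to\infty$. Since $\gamma<a$ is arbitrary, \eqref{eq:indlow} will complete the proof. No constant below depends on $C_*$.

We first build a lattice flow from $0$ to $z$. Take a vector field on $\mathbb R^2$ with divergence $\delta_0-\delta_{e_1}$ that is supported in the disc of radius $2$. For instance, cut off the stream function $\frac1{2\pi}(\arg x-\arg(x-e_1))$ away from the segment $[0,e_1]$. Rotate and rescale the field so that its sink is at $z$, and let $v$ be its flux through the dual edges. Then $v$ is a unit lattice flow from $0$ to $z$. With $\mathfrak d(x)=1+\min\{|x|,|x-z|\}$, it satisfies
\[
|v(x)|\le\frac1{2\pi\mathfrak d(x)}+\frac C{\mathfrak d(x)^2}+\frac C{|z|},\qquad|\nabla v(x)|\le\frac C{\mathfrak d(x)^2}.
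\]
By \eqref{eq:lift}, the left side of \eqref{eq:indlow} is at most $C\log|z|$. So \eqref{eq:indlow} holds on any bounded range of $z$ once $C_*$ is large.

Now let $z$ be large, and assume \eqref{eq:indlow} for lengths up to $|z|/2$. Let $\tilde\sR$ be the resistance between $0^*$ and $z^*$ in $\Gamma(\Lambda_{4|z|},|z|/2)$. Take a Lipschitz partition of unity $(\chi_j)$ adapted to the dyadic annuli about $0$ and about $z$, of radii $r_j$ between $r_0$ and $C|z|$. Apply Lemma \ref{lem:route}, and lift the part of $v$ within distance $Cr_0$ of the endpoints by \eqref{eq:lift}. The error terms add up to a constant. By \eqref{eq:sig},
\[
\E\tilde\sR\le\frac{1+\eps+o(1)}\pi\int_{\log r_0}^{\log|z|}\frac{dt}{\sigma(e^t)}+C\le(1+\eps'')\,\frac{\tau C_*}{\theta_M^2}\,\log^{1-\gamma}|z|+C,
\]
with $\eps''$ as small as we wish.

It remains to insert the weight. Let $h=\log|z|$ and $y\in\Lambda_h$. Effective resistance is a metric, so $\sR_z(y)$ is at most $\tilde\sR$ plus the resistances from $y$ to $0^*$ and from $y+z$ to $z^*$. By \eqref{eq:lift}, these two terms contribute at most $C\log h$ to $\E[w_z(y)\sR_z(y)]$. Let $\bar w$ be the average of $w_z(y)$ over $y\in\Lambda_h$. Its standard deviation is at most $C/h$, and $\|\tilde\sR\|_{L^2}\le C\log|z|$ by \eqref{eq:lift}. By stationarity,
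\[
\E\big[w_z(0)(1+\sR_z(0))\big]\le\E[\bar w\tilde\sR]+C\log h\le(\theta_M^2+o(1))\,\E\tilde\sR+C\log\log|z| .
\]
Since $\tau<1$, the right side is at most $C_*\log^{1-\gamma}|z|$ when $\eps''$ is small and $C_*$ is large. This closes the induction and proves Proposition \ref{prop:flow}. \qed

\begin{thebibliography}{99}
\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111 (1987).
\bibitem{Al} D. Aldous. Stopping times and tightness. \emph{Ann. Probab.} 6 (1978).
\bibitem{Ba} J. B\"aumler. Continuity of the critical value and a shape theorem for long-range percolation. arXiv:2312.04099.
\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29 (2001).
\bibitem{Be} N. Berger. Transience, recurrence and critical behavior for long-range percolation. \emph{Comm. Math. Phys.} 226 (2002).
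\bibitem{BB} N. Berger and M. Biskup. Quenched invariance principle for simple random walk on percolation clusters. \emph{Probab. Theory Related Fields} 137 (2007).
\bibitem{BT} N. Berger and Y. Tokushige. Scaling limits for random walks on long range percolation clusters. arXiv:2403.18532.
\bibitem{BCKW} M. Biskup, X. Chen, T. Kumagai and J. Wang. Quenched invariance principle for a class of random conductance models with long-range jumps. \emph{Probab. Theory Related Fields} 180 (2021).
\bibitem{BK} M. Biskup and T. Kumagai. Quenched invariance principle for a class of random conductance models with long-range jumps. arXiv:1412.0175.
\bibitem{BD} A. Bou-Rabee and P. Dario. Quantitative homogenization for the critical long-range random conductance model. arXiv:2604.21143.
\bibitem{CCK} V. H. Can, D. A. Croydon and T. Kumagai. Spectral dimension of simple random walk on a long-range percolation cluster. \emph{Electron. J. Probab.} 27 (2022).
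\bibitem{CGW} X. Chen, C. Gu and J. Wang. Quantitative stochastic homogenization for long-range random walks with critical jump index. arXiv:2604.21162.
\bibitem{CV} C. Conca and M. Vanninathan. Homogenization of periodic structures via Bloch decomposition. \emph{SIAM J. Appl. Math.} 57 (1997).
\bibitem{CS1} N. Crawford and A. Sly. Simple random walk on long range percolation clusters I: heat kernel bounds. \emph{Probab. Theory Related Fields} 154 (2012).
\bibitem{CS2} N. Crawford and A. Sly. Simple random walk on long-range percolation clusters II: scaling limits. \emph{Ann. Probab.} 41 (2013).
\bibitem{DD} T. Delmotte and J.-D. Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. \emph{Probab. Theory Related Fields} 133 (2005).
\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein and W. D. Wick. An invariance principle for reversible Markov processes. Applications to random motions in random environments. \emph{J. Stat. Phys.} 55 (1989).
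\bibitem{DP} J.-D. Deuschel and A. Pisztora. Surface order large deviations for high-density percolation. \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).
\bibitem{KV} C. Kipnis and S. R. S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{Ki} S. Kirkpatrick. Percolation and conduction. \emph{Rev. Mod. Phys.} 45 (1973).
\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).
\bibitem{NS} A. Naddaf and T. Spencer. Estimates on the variance of some homogenization problems. Preprint, 1998.
\bibitem{Sch} L. S. Schulman. Long range percolation in one dimension. \emph{J. Phys. A} 16 (1983).
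\end{thebibliography}
\end{document}
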